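\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbF}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{T_{\rm mix}}
\newcommand{\FG}{F_{\rm GUE}}
\newcommand{\tY}{\widetilde Y}

\begin{document}
\title[Upper triangular matrix walk]{Upper triangular matrix walk: Cutoff profile and second order term for many columns}
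\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random walk on $n\times n$ uni-upper triangular matrices over a fixed finite field in which each row receives, at rate one, a random multiple of the next row. Ganguly and Martinelli showed that a bounded number $k$ of columns mix by time $n/v+O(k2^k\sqrt n\log^2n)$, where $v$ is the speed of the front of the East process. We determine the cutoff profile. For fixed $k$ it is given by the leftmost of $k$ Brownian particles with asymmetric collisions. If $k\to\infty$, at most like a small power of $n$, the last $k$ columns have the GUE Tracy--Widom profile, in a window of size $\sqrt n\,k^{-1/6}$. In the whole range $1\ll k\ll n$, and for every choice of the columns, we also find the mixing time up to an error $o(\sqrt{kn})$. For the last $k$ columns it equals $n/v+(\kappa+o(1))\sqrt{kn}$, with $\kappa$ an explicit function of the size of the field and of the speed and diffusivity of the East front.
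\end{abstract}
\maketitle

\section{Introduction}
The \emph{upper triangular matrix walk} is a much studied random walk on a nilpotent group. Its states are the $n\times n$ upper triangular matrices over $\bbF_q$ with unit diagonal, and a step adds to some row a uniformly chosen multiple of the row beneath it. We work in continuous time, with each row updated at rate one, and we keep $q$ fixed. The main example is $q=2$.

Stong \cite{Stong} showed that the spectral gap stays bounded away from zero, and Peres and Sly \cite{PS} showed that the mixing time is of order $n$. The zero pattern of one column evolves as the East process. Ganguly, Lubetzky and Martinelli \cite{GLM}, building on work of Blondel \cite{Blondel}, proved that this process has cutoff at time $n/v$ with window $O(\sqrt n)$, where $v$ is the speed of its front. Ganguly and Martinelli \cite{GM} then proved that any bounded number of columns, including the last one, has cutoff at the same time. Theirs is the work closest to the present one. Later results on related chains concern the walk over $\Z/m\Z$ \cite{NS}, a group of columns of the transvection walk \cite{PiS}, and a cutoff criterion for nilpotent groups \cite{HHS} whose degree condition fails for our walk.

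These results do not say how the distance from equilibrium of $k$ columns falls from one to zero, or how long it takes for the correlations between the columns to disappear once each column has mixed. In this paper we (i) identify the cutoff profile for fixed $k$ and for $k$ up to a small power of $n$, and (ii) compute the term of order $\sqrt{kn}$ in the mixing time for all $1\ll k\ll n$ and all choices of the columns.

Although the East process is not known to be integrable, the answers are explicit in terms of two constants attached to a single column. The reason is that linear algebra alone dictates how the fronts of different columns interact. On the diffusive scale they behave like particles of the asymmetric simple exclusion process (ASEP) whose jump rates have ratio $q$. For ASEP on a segment a Tracy--Widom cutoff profile was found by Bufetov and Nejjar \cite{BN}.

\section{Setup, motivations and main results}
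\subsection{Setting and notation}
Fix a prime power $q$ and put
\[
a=\frac1{q+1},\qquad b=\frac q{q+1},\qquad \gamma=b-a=\frac{q-1}{q+1}.
\]
The letters $c,C$ stand for positive constants that depend only on $q$ and may differ between occurrences.

In the matrix walk each row $i<n$, at rate one, is increased by $\xi$ times row $i+1$, where $\xi$ is a fresh uniform element of $\bbF_q$. Let $I=\{i_1>i_2>\dots>i_k\}$ be a set of column indices, listed in \emph{decreasing} order. The rows beyond $i_1$ play no role for these columns, so we always assume $i_1=n$. The columns in $I$ form a Markov chain. Under its stationary law $\pi_I$ the entries above the diagonal are independent and uniform. We write $d_I(t)$ for the total variation distance from $\pi_I$ at time $t$, maximized over the initial state, and $\tmix(I,\eps)=\inf\{t:d_I(t)\le\eps\}$.

\subsection{Earlier bounds and open questions}
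The front of the East process associated with one column satisfies a central limit theorem, with speed $v=v(q)>0$ and variance $\sigma^2=\sigma^2(q)$ per unit time \cite{Blondel,GLM}. We check in the appendix that $\sigma>0$. For several columns the following is known. It is stated in \cite{GM} for $q=2$, with a remark on other prime fields.

\begin{theorem}[\cite{GM}]\label{thm:GM}
Given $k$ and $\eps\in(0,1)$, for all large $n$ and all $I$ of size $k$,
\[
\tmix(I,\eps)\le n/v+Ck2^k\sqrt n\log^2n .
\]
\end{theorem}

The accompanying lower bound, $n/v-O(\sqrt n)$, comes from a single column. This leaves two questions.
\begin{enumerate}
\item What are the window and the profile of the cutoff?
\item How does $\tmix(I,\eps)-n/v$ depend on the number and the position of the columns?
\end{enumerate}

\subsection{Main results}
Let $f:[0,\infty)\to\R^k$ be continuous with $f_1(0)\le\dots\le f_k(0)$. There is a unique continuous pair $(Y,L)$ such that
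\begin{equation}\label{eq:sk}
Y_j=f_j+aL_{j-1}-bL_j\quad(1\le j\le k),\qquad Y_1\le\dots\le Y_k,
\end{equation}
where $L_0=L_k=0$, and for $1\le j<k$ the function $L_j$ starts at $0$, is nondecreasing, and grows only when $Y_j=Y_{j+1}$. This is the theorem of Harrison and Reiman \cite{HR} applied to the gaps $Y_{j+1}-Y_j$. We call $f$ the \emph{driver}. If $f=y+B$ with $B$ a standard Brownian motion in $\R^k$, we call $Y$ the \emph{Brownian system started from $y$}. It was studied in \cite{KPS,SS}. Let $Z_k$ denote $Y_1(1)$ for $k$ particles started from the origin, let $\FG$ be the GUE Tracy--Widom distribution function, and set
\[
\kappa=\frac{2\sigma}{v^{3/2}}\sqrt{\frac{q-1}{q+1}} .
\]

\begin{maintheorem}\label{thm:profile}
Let $\beta=10^{-3}$, let $I=I(n)$ have size $k\le n^\beta$, and let $Y$ be the Brownian system started from $y_j=n+1-i_j$. If $n\to\infty$ and $t/n\to1/v$, then
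\begin{equation}\label{eq:general}
d_I(t)-\bbP\bigl(vt+Y_1(\sigma^2t)\le n\bigr)\longrightarrow0 .
\end{equation}
If $I$ consists of the last $k$ columns, then for every $w\in\R$:
\begin{enumerate}
\item[(a)] for fixed $k$,
\[
d_I\Bigl(\frac nv+\frac{\sigma}{v^{3/2}}\,w\sqrt n\Bigr)\longrightarrow\bbP(Z_k\le-w);
\]
\item[(b)] for $k\to\infty$ with $k\le n^\beta$,
\[
d_I\Bigl(\frac nv+\kappa\sqrt{kn}+\frac\kappa2\,w\,\frac{\sqrt n}{k^{1/6}}\Bigr)\longrightarrow1-\FG(w).
\]
\end{enumerate}
\end{maintheorem}

The variable $Z_1$ is a standard Gaussian. Formula \eqref{eq:mixture} below expresses the law of every $Z_k$ through distributions computed by Tracy and Widom.

\begin{maintheorem}\label{thm:second}
Let $I=I(n)$ have size $k$, where $k\to\infty$ and $k=o(n)$. Then for every $\eps\in(0,1)$,
\[
\tmix(I,\eps)=\max_{1\le j\le k}\Bigl\{\frac{i_j}v+\kappa\sqrt{jn}\Bigr\}+o\bigl(\sqrt{kn}\bigr).
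\]
In particular the last $k$ columns mix at time $n/v+(\kappa+o(1))\sqrt{kn}$.
\end{maintheorem}

Over $\bbF_2$, the error term of Theorem \ref{thm:GM} is thus replaced for large $k$ by $(2+o(1))\sigma\sqrt{kn/(3v^3)}$, and the last $k$ columns attain this value.

\begin{remark}
We have not optimized $\beta$, and we expect a Tracy--Widom profile, suitably centered, for much larger $k$. For $k$ of order $n$, and in particular for the full matrix, our method does not identify the mixing time. The two bounds in Lemma \ref{lem:tv} differ by about $k$ sites, which is then no longer negligible.
\end{remark}

\section{Main ideas and organization of the article}
We reverse the order of the rows, so that fronts move to the right, and we follow the linear span of the columns. A space of dimension $k$ has exactly $k$ distinct fronts. A row by row version of the spanning argument of Peres and Sly \cite{PS} shows that the columns mix essentially when the leftmost of these fronts reaches $n$. This is proved in Section \ref{sec:prelim}, along with other preliminary facts.

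Every nonzero vector of the span evolves as an East process, so its front is a martingale up to a drift and a bounded correction. The $j$th front is shared by exactly $(q-1)q^{j-1}$ vectors. Since the sum of the smallest $q^j-1$ of these martingales is a supermartingale, the ordered fronts nearly solve \eqref{eq:sk}, with $b/a=q$. No information on what happens during a collision is needed. In Section \ref{sec:brown} we turn this into a coupling with the Brownian system, with an error polynomial in $k$. Such couplings were used to obtain Tracy--Widom limits for last passage percolation in thin rectangles in \cite{BS,BM}. We then find the law of $Z_k$ by feeding random vectors into the walk and matching moments with ASEP.

When $k$ is too large for the coupling, we cut time into blocks, in each of which only boundedly many fronts matter. Two dimension counts, one for each bound, allow us to join the blocks. This gives Theorem \ref{thm:second} in Section \ref{sec:second}. The estimates on a single front are proved in the appendix.

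\section{Preliminary results}\label{sec:prelim}
\subsection{Graphical construction and fronts}
Let $\cX$ be the space of functions $u:\Z\to\bbF_q$ whose support is bounded above. The \emph{front} $F(u)$ is the largest point of the support, with $F(0)=-\infty$, and $\cX_x=\{u:F(u)\le x\}$. The \emph{bond} $x$, which joins $x$ to $x+1$, carries a rate one Poisson clock whose rings have independent uniform marks in $\bbF_q$. At a ring with mark $\xi$ we replace $u(x+1)$ by $u(x+1)+\xi u(x)$. A bond is \emph{silent} in a time interval if it does not ring there. The bonds that are silent in $[0,t]$ cut $\Z$ into finite pieces, so the evolution up to time $t$ is a well defined invertible linear map $G_t$ of $\cX$.

Identify row $i$ with the site $n+1-i$. Column $i_j$, extended by zero, becomes a vector whose leftmost nonzero entry is a $1$ at
\[
y_j=n+1-i_j,\qquad 1=y_1<\dots<y_k .
\]
The matrix walk is the restriction of $G_t$ to the sites $1,\dots,n$.

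If $V\subset\cX$ has dimension $k$, then by Gaussian elimination $F$ takes exactly $k$ values $x_1(V)<\dots<x_k(V)$ on $V\setminus\{0\}$, and $V\cap\cX_{x_j(V)}$ has dimension $j$. We call these values the \emph{fronts of $V$}.

The front of one vector moves by steps $\pm1$ at total rate at most one, and it cannot cross a silent bond. We also use \emph{finite speed of propagation} in the following form. There is $C_0$ such that, for $u\ne0$, $s\ge1$ and $D\ge C_0s$, the following holds outside an event of probability $Ce^{-cD}$. Up to time $s$ the front of $G_tu$ stays within $D/4$ of $F(u)$, and its path does not change if we alter $u$ to the left of $F(u)-D/3$ or erase the rings at distance more than $D/3$ from $F(u)$. Indeed a perturbation spreads only along successive rings of consecutive bonds, so both claims are Poisson tail bounds.

\subsection{Concentration and Gaussian approximation for one front}
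A ring of the bond $x$ makes $u(x+1)$ uniform if $u(x)\ne0$, and does nothing otherwise. Hence the \emph{pattern} of $G_tu$, meaning the set of its nonzero sites, is an East process whose facilitating sites have density $1-1/q$. Our input on this process, besides $v>0$, is the following.

\begin{theorem}[{\cite[Theorem 3.1]{GLM}}]\label{thm:GLM}
Let $\nu$ be the invariant law of the pattern seen from the front. There are $\alpha\in(0,1)$ and $v^*>0$ such that, for all $u\neq0$ and $t\ge0$, the law of the pattern of $G_tu$ seen from its front and the law $\nu$, both restricted to $[-v^*t,0]$, are within $Ce^{-t^\alpha}$ in total variation.
\end{theorem}

The next lemma is deduced from it in the appendix.

\begin{lemma}\label{lem:one}
We have $\sigma>0$, and there is a bounded measurable function $h$ on $\cX\setminus\{0\}$ such that for every $u\ne0$:
\begin{enumerate}
\item[(i)] $S^u_r=F(G_ru)-vr+h(G_ru)$, $r=0,1,2,\dots$, is a martingale in the filtration of the graphical construction;
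\item[(ii)] $\E\exp\bigl(\theta(F(G_tu)-F(u)-vt)\bigr)\le Ce^{C\theta^2t}$ for $|\theta|\le1$ and $t\ge0$;
\item[(iii)] for integer $r\ge1$, the variable $F(G_ru)-F(u)-vr$ can be coupled with a centered Gaussian of variance $\sigma^2r$ at $L^2$ distance at most $Cr^{1/2-1/30}$.
\end{enumerate}
\end{lemma}

Summing (ii) over $u$, with $\theta=\pm\min(1,\sqrt{k/t})$, and using Jensen's inequality, we get
\begin{equation}\label{eq:max}
\E\max_{u\in V\setminus\{0\}}|F(G_tu)-F(u)-vt|\le C(\sqrt{kt}+k)\qquad\text{if }1\le\dim V\le k .
\end{equation}

\subsection{Total variation distance and the leftmost front}
Let $V_I$ be the span of the unit vectors at $y_1,\dots,y_k$.

\begin{lemma}\label{lem:tv}
Let $t\ge3n/(4v)$, let $1\le r\le n/2$ be an integer, and put $\delta=Cnq^ke^{-cn}$. Then
\[
\bbP\bigl(x_1(G_tV_I)\le n-r\bigr)-q^{k-r}-\delta\;\le\; d_I(t)\;\le\;\sup_V\bbP\bigl(x_1(G_tV)<n\bigr)+\delta .
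\]
The supremum is over all $V$ with $1\le\dim V\le k$ and $x_j(V)\ge y_j$ for $j\le\dim V$.
\end{lemma}

\begin{proof}
Call $u\neq0$ \emph{slow} if $F(G_tu)-F(u)<n/2$. By Lemma \ref{lem:one}(ii), a given vector is slow with probability at most $Ce^{-cn}$.

For the lower bound, start from the identity. Consider the event that some nontrivial combination of the columns with $y_j\le n/2$ vanishes on $(n-r,n]$. Its $\pi_I$-probability is at most $q^{k-r}$. At time $t$ it occurs whenever $x_1(G_tV_I)\le n-r$ and no vector of $V_I$ is slow.

For the upper bound, fix any initial state. Let $A(t)$ be the state at time $t$, and let $A_x(t)\in\bbF_q^k$ be its row at the site $x$. Let $\cH_x\subset\bbF_q^k$ consist of the vectors supported on $\{j:y_j<x\}$. Under $\pi_I$ the rows are independent, and row $x$ is uniform on $A_x(0)+\cH_x$. For $2\le x\le n$,
\[
A_x(t)=A_x(0)+\sum_\tau\xi_\tau A_{x-1}(\tau),
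\]
where $\tau$ runs over the rings of the bond $x-1$ up to time $t$. Let $E_x$ be the event that the vectors $A_{x-1}(\tau)$ in this sum span $\cH_x$. Condition on all ring times and on the marks of the bonds to the left of the bond $x-1$. This determines $E_2,\dots,E_x$ and $A_1(t),\dots,A_{x-1}(t)$, and on $E_x$ the row $A_x(t)$ is conditionally uniform on $A_x(0)+\cH_x$. Applying this for $x=n,n-1,\dots,2$ gives
\[
\bbP\Bigl(A(t)=A',\ \bigcap_xE_x\Bigr)\le\pi_I(A')\qquad\text{for every state }A' .
\]
The distance from $\pi_I$ is therefore at most the probability that some $E_x$ fails.

Suppose that $E_x$ fails. Then there is a nontrivial combination $u$ of the initial columns with $y_j<x$ such that $(G_\tau u)(x-1)=0$ at each of the rings $\tau$ above. Let $\bar u\ne0$ be obtained from $u$ by erasing the entries at the sites $\ge x$. The evolutions of $u$ and $\bar u$ agree to the left of $x$, so $F(G_t\bar u)<x$. If $x\le n/2$ or $F(\bar u)>n/2$, then $\bar u$ is slow. There are at most $nq^k$ candidates for $\bar u$, so this case has probability at most $\delta$. Otherwise $\bar u$ lies in the span $V$ of the initial columns truncated to $[1,n/2]$, and then $x_1(G_tV)<n$.

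Finally, the leftmost nonzero entry of any nonzero vector of $V$ sits at one of the $y_i$. A $j$-dimensional subspace of $V$ contains a nonzero vector that vanishes at $y_1,\dots,y_{j-1}$. Hence $x_j(V)\ge y_j$.
\end{proof}

\subsection{Asymmetric collisions}
Let $f,Y,L$ be bounded and right-continuous on $[0,T]$. We call $(Y,L)$ an \emph{$\eps$-solution} with driver $f$ if \eqref{eq:sk} holds, $L_0=L_k=0$, and each other $L_j$ starts at $0$ and is nondecreasing, with $dL_j$ carried by $\{Y_{j+1}-Y_j\le\eps\}$. We write $\|\cdot\|$ for the supremum over times and coordinates. The following facts are of a standard kind; for (ii) see \cite{Sar}.

\begin{lemma}\label{lem:sk}\
\begin{enumerate}
\item[(i)] Two $\eps$-solutions whose drivers satisfy $\|f-f'\|\le\eps$ obey $\|L-L'\|+\|Y-Y'\|\le Ck\eps$.
\item[(ii)] For continuous exact solutions, if each $f'_j-f_j$ is nonnegative and nondecreasing, then $Y'_j\ge Y_j$ for all $j$.
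\item[(iii)] In the Brownian system, $Y_j(t)$ has a density bounded by $\sqrt{k/t}$, and $\E e^{\theta(Y_j(1)-\E Y_j(1))}\le e^{\theta^2/2}$ for all real $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $Y_{j+1}-Y_j=f_{j+1}-f_j+L_j-aL_{j-1}-bL_{j+1}$. Let $\Delta_j=\sup(L_j-L_j')\ge0$. If $\Delta_j>0$, the supremum is approached along times at which $Y_{j+1}-Y_j\le\eps$, while always $Y'_{j+1}-Y'_j\ge0$. Thus $\Delta_j\le3\eps+a\Delta_{j-1}+b\Delta_{j+1}$, with $\Delta_0=\Delta_k=0$. The function $3\eps(k-j)/\gamma$ satisfies this relation with equality, so it bounds $\Delta_j$ by the maximum principle. Now exchange the two solutions.

(ii) Adding a constant to all the $f'_j$ just shifts $Y'$, so we may assume $f'_j(0)>f_j(0)$ for all $j$. Suppose there is a first time $\tau$ at which $Y_j(\tau)=Y_j'(\tau)=z$ for some $j$ and $z$. Let $[l,m]$ be the largest interval of indices around $j$ on which both systems equal $z$ at time $\tau$. By maximality $Y_{l-1}(\tau)<z$ if $l>1$, and $Y'_{m+1}(\tau)>z$ if $m<k$. So $L_{l-1}$ and $L'_m$ are constant near $\tau$. Since $qa=b$,
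\[
\sum_{i=l}^mq^i(Y_i'-Y_i)=\sum_{i=l}^mq^i(f'_i-f_i)+aq^l(L'_{l-1}-L_{l-1})+bq^m(L_m-L'_m).
\]
The right side is nondecreasing near $\tau$. The left side is positive before $\tau$ and zero at $\tau$, a contradiction.

(iii) Let $\bar B=k^{-1}\sum_iB_i$. Then $Y_j-\bar B$ is a function of $(B_i-\bar B)_i$, so it is independent of $\bar B$. This gives the bound on the density. By (ii), adding a Cameron--Martin path $g$ to the driver changes $Y_j(1)$ by at most $\int_0^1\max_i|\dot g_i|$, which is at most the Cameron--Martin norm of $g$. Gaussian concentration gives the last claim.
\end{proof}

By (ii), removing the rightmost particles can only increase $Y_1$.

\section{Brownian approximation and the proof of Theorem \ref{thm:profile}}\label{sec:brown}
We state the two main estimates, deduce the theorem from them, and then prove them.

\begin{proposition}\label{prop:coupling}
Let $1\le\dim V=k\le t$. The graphical construction can be coupled with the Brownian system $Y$ started from the fronts of $V$ in such a way that
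\[
\E\max_j\bigl|x_j(G_tV)-vt-Y_j(\sigma^2t)\bigr|\le Ck^3t^{1/2-1/240}.
\]
\end{proposition}

\begin{proposition}\label{prop:Z}\
\begin{enumerate}
\item[(i)] For $w\in\R$, $\ \bbP\bigl(Z_k>-\sqrt\gamma\,(2\sqrt k+wk^{-1/6})\bigr)\to\FG(w)$ as $k\to\infty$.
\item[(ii)] $\E\exp|Z_k+2\sqrt{\gamma k}|\le C$ for all $k\ge1$.
\item[(iii)] For the Brownian system started from any $y_1<\dots<y_k$, and any $z\in\R$,
\[
\bbP(Y_1(1)\le z)\le\sum_{i=1}^k\bbP(y_i+Z_i\le z).
\]
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:profile}}
Let $r=\lceil n^{1/2-\beta}\rceil$. With this $r$, the error terms in Lemma \ref{lem:tv} tend to zero. Since $4\beta<1/240$, Markov's inequality shows that the error in Proposition \ref{prop:coupling} exceeds $r$ with probability $o(1)$, uniformly over $V$ of dimension at most $k$. For each $V$ in the supremum of Lemma \ref{lem:tv}, the leftmost particle of the system started from the fronts of $V$ stochastically dominates $Y_1$, by Lemma \ref{lem:sk}(ii). Therefore
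\[
\bbP\bigl(vt+Y_1(\sigma^2t)\le n-2r\bigr)-o(1)\le d_I(t)\le\bbP\bigl(vt+Y_1(\sigma^2t)\le n+r\bigr)+o(1).
\]
As $r\sqrt{k/n}\to0$, Lemma \ref{lem:sk}(iii) gives \eqref{eq:general}.

For the last $k$ columns we have $y_j=j$, and moving all starting points to the origin changes $Y_1$ by at most $k$. If $t=n/v+\sigma v^{-3/2}z\sqrt n$ with $z=O(\sqrt k)$, then $(n-vt)/(\sigma\sqrt t)=-z+O(k/\sqrt n)$. Brownian scaling and the density bound now yield $d_I(t)=\bbP(Z_k\le-z)+o(1)$. Taking $z=w$ proves (a). Taking $z=\sqrt\gamma(2\sqrt k+wk^{-1/6})$ and using Proposition \ref{prop:Z}(i) proves (b). \qed

\subsection{Proof of Proposition \ref{prop:coupling}}
Write $N=\lfloor t\rfloor$, $x_j(r)=x_j(G_rV)$ and $H=\sup|h|$. Fix an integer constant $K\ge4H+1$. Let $s=\lfloor N^{1/8}\rfloor$ and $D=C_1s$, where $C_1\ge\max(C_0,2K)$ is an integer constant.

\medskip\noindent\emph{Step 1: the fronts nearly solve \eqref{eq:sk}.}
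At each integer time $r$, rank the $q^k-1$ numbers $S_r^u$, $u\in V\setminus\{0\}$, increasingly, breaking ties by a fixed rule. Let $\Gamma_j(r)$ be the set of vectors with ranks $q^{j-1},\dots,q^j-1$. Its size is $\omega_j=(q-1)q^{j-1}$. Among the numbers $F(G_ru)$, those with these ranks all equal $x_j(r)$. Order statistics are $1$-Lipschitz in the supremum norm, so
\begin{equation}\label{eq:close}
|S_r^u-(x_j(r)-vr)|\le H\qquad\text{for }u\in\Gamma_j(r).
\end{equation}
Set $W_j(0)=0$ and define
\[
\tY_j(r)=\frac1{\omega_j}\sum_{u\in\Gamma_j(r)}S^u_r,\qquad
W_j(r+1)-W_j(r)=\frac1{\omega_j}\sum_{u\in\Gamma_j(r)}(S^u_{r+1}-S^u_r).
\]
Each $W_j$ is a martingale, and its increments have uniformly bounded conditional moments of every order. Define $L_0=0$ and $L_1,\dots,L_k$ by
\begin{equation}\label{eq:L}
b\,\omega_jL_j(r)=\sum_{i\le j}\omega_i\bigl(\tY_i(0)+W_i(r)-\tY_i(r)\bigr).
\end{equation}
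Since $b\omega_{j-1}=a\omega_j$, subtracting consecutive equations gives
\[
\tY_j=\tY_j(0)+W_j+aL_{j-1}-bL_j .
\]
With $\Gamma_{\le j}=\Gamma_1\cup\dots\cup\Gamma_j$ we have
\[
b\,\omega_j\bigl(L_j(r+1)-L_j(r)\bigr)=\sum_{u\in\Gamma_{\le j}(r)}S^u_{r+1}-\sum_{u\in\Gamma_{\le j}(r+1)}S^u_{r+1}\ \ge0,
\]
because the last sum is over the $q^j-1$ smallest values. The same identity shows that $L_k=0$.

Let $J$ be the maximum of $|S^u_{r+1}-S^u_r|$ over $u\in V\setminus\{0\}$ and $r<N$. These increments have uniform exponential tails, so $\E J\le C(k+\log N)$. If $L_j$ increases at time $r+1$, then some $u$ leaves $\Gamma_{\le j}$ and some $u'$ enters it. Since $S^u_r\le S_r^{u'}$, we get $S^u_{r+1}-S^{u'}_{r+1}\le2J$. By \eqref{eq:close} it follows that $\tY_{j+1}(r+1)-\tY_j(r+1)\le2J+4H$. Thus $(\tY,L)$, extended as a step function, is a $(2J+4H)$-solution on $[0,t]$ with driver $\tY(0)+W$.

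\medskip\noindent\emph{Step 2: the fronts are rarely close.}
Let $g_j=x_{j+1}-x_j$ for $j<k$, and $g_k=\infty$. Call the time $r$ \emph{crowded} if $g_j(r)\le D$ for some $j$. We claim that
\begin{equation}\label{eq:crowded}
\E\,\#\{r<N:\ r\text{ is crowded}\}\le CkD\sqrt{kN}.
\end{equation}
Call $r$ \emph{$j$-free} if $K\le g_j(r)\le D+K$ and $g_{j+1}(r)\ge K$. Let $\cA_x$ be the event that, during $(r,r+1]$, the bonds $x-1$ and $x+K$ are silent, while the bonds $x,\dots,x+K-1$ ring once each, in this order and with nonzero marks. On $\cA_x$, every vector with front $x$ moves its front to $x+K$.

Suppose that $r$ is crowded, and let $j$ be the largest index with $g_j(r)\le D$. With conditional probability at least $c$, the event $\cA_{x_{j+1}}$ occurs and the bonds $x_j-1$, $x_j$ and (if $j+2\le k$) $x_{j+2}-1$ are silent. These requirements are compatible because $g_{j+1}>D\ge2K$. In that case $x_j$ stays put, $x_{j+1}$ advances by $K$, and $x_{j+2}$ does not decrease. So $r+1$ is $j$-free. It is therefore enough to show, for each $j<k$, that the expected number of $j$-free times $r\le N$ is at most $CD\sqrt{kN}$.

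Let $\tilde g=\tY_{j+1}-\tY_j\ge0$, and let $\zeta_r$ be the increment of the martingale $W_{j+1}-W_j$ from $r$ to $r+1$. Suppose that $r$ is $j$-free. As $K>2H$, the set $\Gamma_{j+1}(r)$ consists exactly of the vectors whose current front is $x_{j+1}$, and the vectors of $\Gamma_j(r)$ have fronts at most $x_j$. Suppose moreover that $\cA_{x_{j+1}}$ occurs and the bond $x_j$ is silent. By \eqref{eq:close}, the increment of $W_{j+1}$ is then at least $K-v-2H$, and that of $W_j$ is at most $-v+2H$. Hence at a $j$-free time $\zeta_r\ge1$ with conditional probability at least $c$. At such a time we also have $\tilde g(r)+1\le2D$.

Let $\phi$ be the convex function with $\phi(0)=0$ and $\phi'(z)=\min(z_+/(2D),1)$. The quantity $\phi(\tilde g+\zeta_r)-\phi(\tilde g)-\phi'(\tilde g)\zeta_r$, with $\tilde g=\tilde g(r)$, is always nonnegative. It is at least $1/(4D)$ if $r$ is $j$-free and $\zeta_r\ge1$. Put $\Lambda=L_{j-1}+L_{j+1}$. By Step 1,
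\[
\tilde g(r+1)\ge\tilde g(r)+\zeta_r-\bigl(\Lambda(r+1)-\Lambda(r)\bigr).
\]
Since $\phi$ is nondecreasing and $1$-Lipschitz, taking expectations and summing over $r\le N$ gives
\[
\frac cD\,\E\,\#\{r\le N:\ r\text{ is $j$-free}\}\le\E|\tilde g(N+1)-\tilde g(0)|+\E\Lambda(N+1).
\]
By \eqref{eq:max}, \eqref{eq:close} and the Lipschitz property of order statistics, $\E|\tY_i(N+1)-\tY_i(0)|\le C\sqrt{kN}$ for every $i$. Taking expectations in \eqref{eq:L}, and using $\sum_{i\le j}\omega_i\le2\omega_j$, gives the same bound for $\E\Lambda(N+1)$. This proves \eqref{eq:crowded}.

\medskip\noindent\emph{Step 3: the driver is nearly Brownian.}
Divide $[0,N]$ into blocks of length $s$ and a remainder. Consider a block that starts at an uncrowded time $r$, and condition on the past. Choose $u_j\in G_rV$ with front $x_j(r)$. Let $\chi_j+vs$ be the displacement of the front of $u_j$ during the block when the rings at distance more than $D/3$ from $x_j(r)$ are erased. The $\chi_j$ use disjoint sets of bonds, so they are independent.

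By finite speed of propagation, outside an event of probability $Cke^{-cs}$ the following holds. Each $\chi_j+vs$ is the true displacement, and the fronts of the $u_j$ stay at mutual distance at least $D/2>2H$ throughout the block. They are then the fronts of the whole space, and the sets $\Gamma_j$ do not change during the block. So the increment of $W_j$ over the block equals that of $\tY_j$, and it is within $2H$ of $\chi_j$. All these variables have fourth moments at most $Cs^4$, and $k\le(2s)^8$. By the Cauchy--Schwarz inequality, $\chi_j$ is therefore at $L^2$ distance at most $C$ both from the increment of $W_j$ and from the true displacement minus $vs$.

Couple each $\chi_j$ separately, by quantiles and with independent auxiliary randomness, with a centered Gaussian of variance $\sigma^2s$. By Lemma \ref{lem:one}(iii), we obtain a vector of independent Gaussians whose $j$th coordinate differs from the increment of $W_j$ by a centered variable of variance at most $Cs^{1-1/15}$. For a block with a crowded start take instead an independent Gaussian vector; the variance of the difference is then at most $Cs$.

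In both cases the conditional law of the Gaussian vector given the past is the same. We may thus regard these vectors as the block increments of $B(\sigma^2\,\cdot)$, for a standard Brownian motion $B$ in $\R^k$. At the endpoints of the blocks, $W_j-B_j(\sigma^2\,\cdot)$ is a martingale. By Doob's inequality and \eqref{eq:crowded}, its maximal absolute value has second moment at most
\[
C\bigl(Ns^{-1/15}+s\cdot kD\sqrt{kN}\bigr)\le Ck^{3/2}N^{1-1/120}.
\]
Inside a block or the remainder, $W_j$ moves by at most $sJ$. The largest oscillation of a coordinate of $B(\sigma^2\,\cdot)$ over these intervals has mean at most $C\sqrt{s\log(2N)}$. Summing over $j$, we find
\[
\E\sup_{\tau\le t}\max_j|W_j(\lfloor\tau\rfloor)-B_j(\sigma^2\tau)|\le Ck^2N^{1/2-1/240}.
\]
Apply Lemma \ref{lem:sk}(i) to $\tY$ and $Y(\sigma^2\,\cdot)$, with $\eps$ equal to this supremum plus $2J+4H$. The proposition follows from \eqref{eq:close}, together with \eqref{eq:max} for the time interval $[N,t]$. \qed

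\subsection{Random vectors, ASEP, and the proof of Proposition \ref{prop:Z}}\label{sec:random}
Let $R_N(x,z)$ be the dimension of the restriction of $G_N\cX_x$ to the sites in $(z,\infty)$. It is finite, because of the silent bonds. A \emph{uniform vector} of $\cX_x$ has independent uniform entries at the sites $\le x$ and is independent of the graphical construction. Let $U_m$ be the span of $m$ independent uniform vectors of $\cX_0$; almost surely it has dimension $m$. Given $G_N$, the images of these vectors, restricted to $(z,\infty)$, are independent and uniform in a space of dimension $R_N(0,z)$. Hence
\begin{equation}\label{eq:random}
\bbP\bigl(x_m(G_NU_m)\le z\bigr)=\E\, q^{-mR_N(0,z)},\qquad
\bbP\bigl(x_1(G_NU_m)>z\bigr)=\E\, p_m(R_N(0,z)),
\end{equation}
where
\[
p_m(R)=\prod_{l=0}^{m-1}(1-q^{l-R})
\]
is the probability that $m$ uniform vectors of $\bbF_q^R$ are linearly independent. Note that $p_m$ is a polynomial in $q^{-R}$ and is nondecreasing in the integer $R\ge0$. It vanishes for $R<m$, and
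\begin{equation}\label{eq:p}
\max(1/4,\,1-q^{m-R})\le p_m(R)\le1-q^{m-1-R}\qquad(R\ge m).
\end{equation}
The fronts of $U_m$ do not depend on $N$. By Proposition \ref{prop:coupling} and Lemma \ref{lem:sk}(i), the vector with coordinates $(x_j(G_NU_m)-vN)/(\sigma\sqrt N)$ converges in law to $Y^{(m)}(1)$, where $Y^{(m)}$ is the Brownian system of $m$ particles started from the origin.

Now consider ASEP on $\Z$, with right jump rate $b$ and left jump rate $a$, started with particles exactly at the sites $\le0$. Let $\cN_x(t)$ be the number of particles to the right of $x$ at time $t$. We quote two results.

\smallskip\noindent\emph{Duality} (\cite{Sch}, \cite[Theorem 4.2]{BCS}). For distinct integers $x_1,\dots,x_m$,
\begin{equation}\label{eq:duality}
\E\prod_{i=1}^mq^{-\cN_{x_i}(t)}=\E\prod_{i=1}^mq^{-\max(z_i(t),0)},
\end{equation}
where $z_1<\dots<z_m$ is the $m$-particle ASEP with the same rates, started from $\{-x_1,\dots,-x_m\}$.

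\smallskip\noindent\emph{Leading particles.} The limit $P_m(y)=\lim_{t\to\infty}\bbP(\cN_{\lfloor\gamma t+y\sqrt t\rfloor}(t)\ge m)$ exists. It is given by a contour integral of a Fredholm determinant in \cite[Theorem 2]{TW}. By \cite[Section 2]{Nej}, which builds on \cite{BO},
\begin{equation}\label{eq:nejjar}
\lim_{m\to\infty}P_m\bigl(-\sqrt\gamma\,(2\sqrt m+wm^{-1/6})\bigr)=\FG(w).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:Z}]
We first recall why the $m$-particle ASEP converges to the Brownian system (cf.\ \cite{KPS,SS}). Start it from a fixed configuration, and let $L_j(t)$ be the time spent with $z_{j+1}=z_j+1$. Then $(z_j(t)-\gamma t)_j$ and $L$ form a $1$-solution, whose driver has martingale coordinates of variance at most $t$. Comparing with the zero solution through Lemma \ref{lem:sk}(i) gives $\E L_j(t)=O(\sqrt t)$. Up to its starting point, the $j$th coordinate of the driver is the compensated walk of all attempted jumps of particle $j$, minus the compensated sum of the blocked jumps. The latter is a martingale of variance at most $\E(L_{j-1}(t)+L_j(t))=o(t)$. Donsker's theorem and Lemma \ref{lem:sk}(i) now show that $((z_j(t)-\gamma t)/\sqrt t)_j$ converges in law to $Y^{(m)}(1)$.

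Fix $y\in\R$ and let $x=\lfloor\gamma t+y\sqrt t\rfloor$. Since $\cN_x$ is monotone in $x$, the variable $q^{-m\cN_x(t)}$ lies between the products on the left of \eqref{eq:duality} for $x_i=x-i$ and for $x_i=x+i$. For both choices the right side of \eqref{eq:duality} tends to $\bbP(Y^{(m)}_m(1)\le y)$, as $Y^{(m)}_m(1)$ has no atoms. Together with the first identity in \eqref{eq:random}, this gives for every $m$
\[
\lim_{t\to\infty}\E\, q^{-m\cN_x(t)}=\bbP\bigl(Y_m^{(m)}(1)\le y\bigr)=\lim_{N\to\infty}\E\, q^{-mR_N(0,\lfloor vN+\sigma y\sqrt N\rfloor)} .
\]
Because $p_k$ is a polynomial in $q^{-R}$, the second identity in \eqref{eq:random} yields $\bbP(Z_k>y)=\lim_t\E\,p_k(\cN_x(t))$. Summing by parts,
\begin{equation}\label{eq:mixture}
\bbP(Z_k>y)=\sum_{m\ge k}\bigl(p_k(m)-p_k(m-1)\bigr)P_m(y).
\end{equation}
The weights are nonnegative and sum to one. By \eqref{eq:p}, those with $m>k+l$ sum to at most $q^{-l}$. For fixed $l$ we have $\sqrt{k+l}-\sqrt k=o(k^{-1/6})$. The convergence in \eqref{eq:nejjar} is uniform in $w$, by monotonicity and the continuity of $\FG$. This proves (i).

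By (i), the median of $Z_k$ is $-2\sqrt{\gamma k}+O(1)$. So (ii) follows from Lemma \ref{lem:sk}(iii).

For (iii), put $n_i=\lfloor\sigma y_i\sqrt N\rfloor$ and $z'=\lfloor vN+\sigma z\sqrt N\rfloor$. Let $V$ be spanned by independent uniform vectors $u_i$ of $\cX_{n_i}$, $1\le i\le k$. Every line of $V$ contains a vector of the form $u_i+\sum_{l<i}c_lu_l$. For given $i$ there are $q^{i-1}$ such vectors, and each is uniform in $\cX_{n_i}$. Condition on $G_N$ and write $R=R_N(n_i,z')$. The probability that one of these $q^{i-1}$ vectors is mapped into $\cX_{z'}$ is at most $\min(1,q^{i-1-R})\le1-p_i(R)$. By \eqref{eq:random} and translation invariance,
\[
\bbP\bigl(x_1(G_NV)\le z'\bigr)\le\sum_{i=1}^k\bbP\bigl(n_i+x_1(G_NU_i)\le z'\bigr).
\]
As $N\to\infty$ we have $x_i(V)/(\sigma\sqrt N)\to y_i$ in probability. Proposition \ref{prop:coupling} and Lemma \ref{lem:sk} let us pass to the limit on both sides.
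\end{proof}

\section{Coarse graining and the proof of Theorem \ref{thm:second}}\label{sec:second}
The theorem follows from a variational formula for the leftmost front.

\begin{proposition}\label{prop:lln}
Let $k\to\infty$ and $t/k\to\infty$. Then, in probability and uniformly over $V$ with $1\le\dim V\le k$,
\[
x_1(G_tV)=vt+\min_{j\le\dim V}\bigl\{x_j(V)-2\sigma\sqrt{\gamma jt}\bigr\}+o\bigl(\sqrt{kt}\bigr).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:second}}
Let $t_*$ be the maximum in the statement, and let $t=t_*+\eta\sqrt{kn}$ with $\eta\ne0$ fixed. Then $t/n\to1/v$, so $2\sigma\sqrt{\gamma jt}=v\kappa\sqrt{jn}+o(\sqrt{kn})$ uniformly in $j\le k$. Since $y_j=n+1-i_j$, we get
\[
vt+\min_{j\le k}\bigl\{y_j-2\sigma\sqrt{\gamma jt}\bigr\}=n+(v\eta+o(1))\sqrt{kn}.
\]
Apply Lemma \ref{lem:tv} with $r=2k=o(\sqrt{kn})$. Its error terms tend to zero because $1\ll k\ll n$. By Proposition \ref{prop:lln}, the upper bound tends to $0$ if $\eta>0$, and the lower bound tends to $1$ if $\eta<0$. \qed

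\subsection{Coarse graining: proofs}
Fix an integer $\ell\ge2$ and put $\varphi(i)=2\sqrt{\gamma i}+i/\ell$. The constants $C$ below do not depend on $\ell$. The point of the next lemma is that it holds in every dimension.

\begin{lemma}\label{lem:step}
Let $N\ge N_0(\ell)$ and $z\in\R$. Let $V\neq\{0\}$ be any finite dimensional space with $x_i(V)\ge z+\sigma\sqrt N\,\varphi(i-1)$ for all $i$. Then
\[
\E\exp\Bigl(-\frac{x_1(G_NV)-z-vN}{\sigma\sqrt N}\Bigr)\le C\ell .
\]
\end{lemma}

\begin{proof}
Put $X(u)=(F(G_Nu)-z-vN)/(\sigma\sqrt N)$ and $\mu=4\ell\log q\ge2$. Assume $\sigma\sqrt N\ge\mu$. If $F(u)=x_i(V)$, Lemma \ref{lem:one}(ii) gives $\E e^{-\mu X(u)}\le Ce^{C\mu^2}q^{-4(i-1)}$, and $V$ has fewer than $q^i$ such vectors. These bounds are summable in $i$, which has two consequences. First, $\max_ue^{-X(u)}$ has $L^2$ norm bounded in terms of $\ell$ alone. Second, there is $i_0=i_0(\ell)$ such that the maximum over the vectors whose front has index $i>i_0$ has mean at most one. We may therefore assume $\dim V\le i_0$.

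Let $Y$ be the Brownian system started from $(\varphi(i-1))_{i\le\dim V}$. By Proposition \ref{prop:coupling}, scaling and Lemma \ref{lem:sk}(ii), there is a coupling in which $\min_uX(u)\ge Y_1(1)-1$ outside an event of probability $Ci_0^3N^{-1/240}$. By the $L^2$ bound, this event contributes at most one to the expectation when $N$ is large. Finally, parts (iii) and (ii) of Proposition \ref{prop:Z} give
\[
\E e^{-Y_1(1)}\le\sum_ie^{-\varphi(i-1)}\,\E e^{-Z_i}\le C\sum_{i\ge1}e^{-(i-1)/\ell}\le C\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lln}]
In both halves of the proof we cut time into $m\le k$ blocks of length $N=\lfloor t/m\rfloor$, so that $N\to\infty$. By \eqref{eq:max}, the leftover time $t-mN<k$ moves the leftmost front by $O(k)=o(\sqrt{kt})$ in mean. It is thus enough to estimate $x_1(G_{mN}V)$. We send $\ell$ to infinity last.

\medskip\noindent\emph{Lower bound.}
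Take $m=\lceil k/\ell\rceil$ and put $X_j(r)=(x_j(G_{rN}V)-vrN)/(\sigma\sqrt N)$. Given the past at time $rN$, choose a subspace $V'$ of $G_{rN}V$ whose fronts are the fronts $x_i=x_i(G_{rN}V)$ with $i\ge j$. It has codimension $j-1$, so its image at time $(r+1)N$ meets every $j$-dimensional subspace of $G_{(r+1)N}V$ nontrivially. Hence the leftmost front of this image is at most $x_j(G_{(r+1)N}V)$. Lemma \ref{lem:step}, applied to $V'$ with $z=\min_{i\ge j}\{x_i-\sigma\sqrt N\varphi(i-j)\}$, gives
\[
\E\bigl[e^{-X_j(r+1)}\,\big|\,\text{past}\bigr]\le C\ell\sum_{i\ge j}e^{-X_i(r)+\varphi(i-j)} .
\]
Iterating this bound produces a sum over sequences $1=j_0\le j_1\le\dots\le j_m\le\dim V$. There are at most $\binom{k+m}m\le(e(\ell+1))^m$ of them. By concavity, each satisfies $\sum_r\varphi(j_r-j_{r-1})\le2\sqrt{\gamma mj_m}+m$. Therefore
\[
\E e^{-X_1(m)}\le(C\ell^2)^m\exp\Bigl(-\min_j\bigl\{X_j(0)-2\sqrt{\gamma mj}\bigr\}\Bigr).
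\]
By Markov's inequality, with probability at least $1-e^{-m}$,
\[
x_1(G_{mN}V)\ge vmN+\min_j\bigl\{x_j(V)-2\sigma\sqrt{\gamma jt}\bigr\}-Cm\sqrt N\log\ell .
\]
Here $m\to\infty$, and for $k\ge\ell$ the last term is at most $C\sqrt{kt}\,\ell^{-1/2}\log\ell$ in absolute value.

\medskip\noindent\emph{Upper bound.}
Let $j$ attain the minimum and write $x=x_j(V)$. Passing to a subspace can only increase the leftmost front, so we may replace $V$ by $V\cap\cX_x$, which has dimension $j$. If $j<\ell$, then $\sqrt{jt}=o(\sqrt{kt})$, and it suffices to apply Lemma \ref{lem:one}(ii) to one vector of $V$. Otherwise take $m=\lfloor j/\ell\rfloor$.

In the notation of Section \ref{sec:random}, let $\Theta=\min\{z:R_N(0,z)<\ell\}$. This is finite, because $R_N(0,z)$ is nonincreasing in $z$, is at least $-z$, and vanishes for large $z$. By \eqref{eq:random} and \eqref{eq:p},
\[
\bbP(\Theta>z)\le4\,\bbP\bigl(x_1(G_NU_\ell)>z\bigr).
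\]
The fronts of $U_\ell$ are nonpositive. Proposition \ref{prop:coupling}, Lemma \ref{lem:sk}(ii) and Proposition \ref{prop:Z}(ii) therefore give, for $N$ large in terms of $\ell$,
\[
\E\bigl(\Theta-vN+2\sigma\sqrt{\gamma\ell N}\bigr)_+\le C\sqrt N .
\]
By the definition of $\Theta$, for any subspace $V'\subset\cX_0$ the space $G_NV'\cap\cX_\Theta$ has codimension less than $\ell$ in $G_NV'$. Apply this fact, suitably translated, in each of the $m$ blocks, each time keeping only the smaller space. Since $j>m(\ell-1)$, a nonzero vector survives. Thus $x_1(G_{mN}V)\le x+\Theta_1+\dots+\Theta_m$, where each $\Theta_r$ has the law of $\Theta$. It follows that
\[
\E\bigl(x_1(G_{mN}V)-x-vmN+2\sigma m\sqrt{\gamma\ell N}\bigr)_+\le Cm\sqrt N\le C\sqrt{kt/\ell}.
\]
Finally $\sqrt{jt}-m\sqrt{\ell N}\le\sqrt{\ell t}+k=o(\sqrt{kt})$, and Markov's inequality completes the proof.
\end{proof}

\appendix
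\section{Proof of Lemma \ref{lem:one}}
The front advances at rate $1-1/q$. It retreats at rate $1/q$ when the entry to its left is nonzero. By Theorem \ref{thm:GLM}, its expected drift at time $t$ is $v+O(e^{-ct^\alpha})$, uniformly in $u$. Hence
\[
h_T(u)=\E F(G_Tu)-F(u)-vT
\]
converges to a bounded function $h$, with $|h-h_T|\le Ce^{-cT^\alpha}$. The Markov property gives
\[
\E[F(G_1u)-v+h_T(G_1u)]=F(u)+h_{T+1}(u),
\]
and (i) follows as $T\to\infty$.

The number of jumps of the front in unit time is dominated by a Poisson variable of mean one. So the increments of $S^u$ are centered and have uniformly bounded conditional exponential moments. Their conditional Laplace transforms are then at most $e^{C\theta^2}$ for $|\theta|\le1$, which gives (ii).

For (iii), let $\psi(u)=\E(S_1^u-S^u_0)^2$. This is a bounded function of the pattern seen from the front. It is bounded away from zero, because with probability at least $c$ the front advances by more than $v+2\sup|h|+1$ in unit time. Put $\bar\sigma^2=\nu(\psi)>0$. Replacing $h$ by $h_T$ changes $\psi$ by at most $Ce^{-cT^\alpha}$, and turns it into
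\[
\psi_T(u)=\E\bigl(\E[F(G_{T+1}u)\mid G_1]-\E F(G_Tu)-v\bigr)^2 .
\]
Suppose that the patterns of $u$ and $u'$ agree within a large distance $D$ of their fronts. We may take both vectors to have front $0$ and entries in $\{0,1\}$. For $T=D/C_0-1$, finite speed of propagation gives $|\psi_T(u)-\psi_T(u')|\le Ce^{-cD}$. Thus $|\psi(u)-\psi(u')|\le Ce^{-cD^\alpha}$. Taking $D=\lfloor v^*r\rfloor$ in Theorem \ref{thm:GLM}, we get $\sup_u|\E\psi(G_ru)-\bar\sigma^2|\le Ce^{-cr^\alpha}$. By the Markov property,
\[
\E\Bigl(\sum_{i<r}\psi(G_iu)-\bar\sigma^2r\Bigr)^2\le Cr .
\]

We now use the martingale Berry--Esseen bound \cite[Theorem 1]{Hae}. It states that, for martingale differences $X_1,\dots,X_r$, the Kolmogorov distance between $\sum_iX_i$ and a standard Gaussian is at most
\[
C\Bigl(\sum_i\E X_i^4+\E\Bigl|\sum_i\E[X_i^2\mid\mathcal F_{i-1}]-1\Bigr|^2\Bigr)^{1/5}.
\]
For $(S^u_r-S_0^u)/(\bar\sigma\sqrt r)$ this distance is therefore at most $Cr^{-1/5}$. In particular $\bar\sigma=\sigma$. By (ii), these variables have uniform exponential tails. So in the quantile coupling with a standard Gaussian, the $L^1$ distance is at most $Cr^{-1/10}$ and the $L^4$ distance is at most $C$. The inequality $\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$ bounds the $L^2$ distance by $Cr^{-1/30}$. Since $h$ is bounded, (iii) follows. \qed

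\end{document}
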